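# Small-Time Control of a Confined Quantum Particle by a Uniform Electric Field

Claude

*Autonomous unpublished manuscript*

**Abstract**

A simple way to act on a charged particle in an impenetrable container is to apply an electric field that depends on time but not on position. Equivalently, one can shake the container. On an interval this model has long been a test case for quantum control [Beauchard and Coron, J. Funct. Anal. **232** (2006) 328–389]. In higher dimensions, approximate controllability of confined particles was known in large time, under spectral conditions that hold generically. Small times are more delicate. For a smooth subquadratic potential in the whole space, a uniform field needs a positive minimal time [Beauchard, Coron and Teismann, Math. Methods Appl. Sci. **41** (2018)]. Small-time controllability was obtained recently on manifolds without boundary, using control potentials that are not all linear [Beauchard and Pozzoli, arXiv:2410.02383].

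We prove that with hard walls a uniform field is enough. For every smooth, bounded, connected container in dimension two or more, every bounded static potential and every time $T>0$, the propagators at time $T$ are strongly dense in the unitary group. There is no assumption on the spectrum, the topology or the symmetries of the container. For convex containers with arbitrary boundary, we prove that the same conclusion holds if and only if the container is not an orthogonal product.

## 1 Introduction

A uniform force gives the same acceleration to every part of a wave packet. In free space it changes the mean position and momentum, but it gives no control over the shape of the packet. In a container the situation is different, because the field can throw the particle against the walls. We study how much control this provides, and how quickly.

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be the container. In suitable units the wave function satisfies
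$$
i\partial_t\psi=\big(-\Delta+V(x)+u(t)\cdot x\big)\psi\ \text{ in }\Omega,\qquad \psi=0\ \text{ on }\partial\Omega. \tag{1.1}
$$
Here $V$ is a fixed bounded real potential and $u(t)\in\mathbb R^n$ is the control. This is the dipole model of a quantum dot. It also describes, in the moving frame, a container that is translated with acceleration $2u(t)$.

Exact controllability in $L^2(\Omega)$ is impossible [1]. The one-dimensional moving box was proposed by Rouchon [24]. Beauchard [2] and Beauchard and Coron [4] proved controllability results for it in large time, and Coron [11] showed that local controllability with small controls fails in small time. In higher dimensions the linearized problem was studied in [3]. Global approximate controllability in large time is known under non-resonance and coupling conditions, which hold for generic potentials [10, 19, 20].

Much less is known in small time. For smooth subquadratic $V$ on $\mathbb R^n$, a uniform field cannot control the particle in arbitrarily small time [5]. Duca and Nersesyan [13] obtained small-time control of phases on the torus. Beauchard and Pozzoli [6, 7] then proved small-time global approximate controllability on $\mathbb R^n$ and on the torus, with suitable nonlinear control potentials. In [7] they pose as an open problem the determination of the configurations that have this property. Their method uses Lie brackets on a manifold without boundary. For (1.1) the formal brackets produce only polynomials of degree at most two in position and momentum when $V=0$, and they do not see the walls. We know of no earlier small-time global result for a Dirichlet problem in dimension $n\geq 2$.

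We settle the problem for (1.1) in all smooth containers and in all convex containers. Let $U^V_u(T)$ be the propagator from time $0$ to time $T$. Suppose that $\Omega$ is bounded, connected and smooth. By Theorem 3.9, for every $T>0$, every unitary $U_*$, all $\psi_1,\dots,\psi_m\in L^2(\Omega)$ and every $\eta>0$, there is a smooth control such that
$$
\|U^V_u(T)\psi_j-U_*\psi_j\|<\eta,\qquad j=1,\dots,m .
$$
By Theorem 3.11, a bounded convex container has this property if and only if it is not an orthogonal product. Thus a disc, an annulus, a ball and any triangle are controllable in arbitrarily small time, whereas a rectangle and a right circular cylinder are not. The controls are large, and we do not estimate their size.

The proof has three stages. First, a sequence of increasingly fast collisions with the wall gathers the wave function into a small ball. Second, fast shaking acts as a position measurement, and repeated measurements create an effective wall that compresses the wave function to an arbitrarily small scale. Third, at that scale the wall is flat. If a pulse $e^{i\xi x_1}$ is applied when only part of a fast packet has been reflected, the packet emerges with the phase $e^{i\xi|x_1-c|}$. These nonlinear phases generate all unitary operators. To describe the measurements we work with weak limits of propagators, which need not be unitary.

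We use several known techniques. The approximation of a fast packet by a rigid translation is the basis of the method of Enss and Weder [14]; see Weder [26] for time-dependent pulses in the presence of an impenetrable body. The measurements are handled with the Zeno formula of Exner and Ichinose [15], and the compression with the scaling solutions of Berry and Klein [8]. Dilations were used to shorten control times in [6]. Lemma 3.7 uses the saturation argument of [13]. The weighted distance in Subsection 2.5 is that of Lions and Sznitman [17], and the pursuit argument there is a continuous version of one used for particles on a grid [18].

Section 2 contains the propagation estimates and the other tools. Section 3 carries out the three stages, and ends with the main result, Theorem 3.9, and its consequences.

We now fix the notation. The scalar product is antilinear in the first factor. Functions on a subset of $\mathbb R^n$, and operators on such functions, are extended by zero. We write $1_D$ for the indicator of $D$ and for multiplication by it. The operator $H_D$ is $-\Delta$ on $D$ with Dirichlet conditions, and $H_0:=H_\Omega$. We set
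$$
K_\xi f:=e^{i\xi\cdot x}f,\qquad \tau_af(x):=f(x-a),\qquad \Lambda_\varepsilon f(x):=\varepsilon^{-n/2}f(x/\varepsilon).
$$

For other recent small-time results, on spaces without boundary, see [9, 21, 22, 23]. Control by slow deformations of the container is studied in [12].

## 2 Preliminary Results

### 2.1 The Container

We call $\Omega$ a *product* if $\Omega=\Omega_1\times\Omega_2$ with respect to an orthogonal decomposition of $\mathbb R^n$ into two nonzero subspaces. Except in Theorem 3.11, $\Omega$ is bounded, open and connected, and satisfies one of the following conditions.

- **(S)** The boundary is of class $C^\infty$. We denote the outer unit normal by $\nu$.
- **(C)** $\Omega$ is convex and is not a product.

We need two standard facts about an open convex set $D$. A function in $H^1(\mathbb R^n)$ that vanishes outside $D$ belongs to $H^1_0(D)$. Moreover, $\overline D$ is the intersection of its supporting half-spaces at the *regular* boundary points, that is, the points with a unique supporting hyperplane [25].

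### 2.2 The Unitary Propagator

The perturbation $V+u(t)\cdot x$ is bounded. Hence the Dyson series defines a unitary propagator for every $u\in L^1((0,T);\mathbb R^n)$. Duhamel's formula gives
$$
\|U^V_u(T)-U^0_u(T)\|\le T\|V\|_\infty,\qquad 
\|U^V_u(T)-U^V_{u'}(T)\|\le \sup_\Omega|x|\,\|u-u'\|_{L^1}. \tag{2.1}
$$
Until Theorem 3.9 we take $V=0$.

We use the following criterion several times [16, Chapters VIII and IX]. If $A_k$ and $A$ are self-adjoint and $A_k\varphi\to A\varphi$ for every $\varphi$ in a core of $A$, then $e^{-itA_k}\to e^{-itA}$ strongly.

### 2.3 Weak Limits of Propagators

Let $\mathcal U_T$ be the set of propagators of piecewise constant controls of duration at most $T$. For $T\ge0$ define
$$
\mathcal S_T:=\bigcap_{T'>T}\overline{\mathcal U_{T'}},
$$
with closures in the weak operator topology. Each $\mathcal S_T$ is a weakly compact set of contractions, and $\mathcal S_0=\bigcap_{T>0}\mathcal S_T$. The transpose of $A$ is defined by $A^{\rm t}\psi:=\overline{A^*\overline\psi}$.

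**LEMMA 2.1.** *We have $\mathcal S_T\mathcal S_{T'}\subset\mathcal S_{T+T'}$, and $\mathcal S_T$ is invariant under transposition. Moreover, $e^{-itH_0}\in\mathcal S_t$ for $t\geq0$, and $K_\xi\in\mathcal S_0$ for all $\xi$.*

*Proof:* Controls can be concatenated, and multiplication is weakly continuous in each factor separately. Taking the two limits one after the other gives the inclusion. Transposition is weakly continuous. Since the Hamiltonians are real, it maps the propagator of a control to the propagator of the time-reversed control. The zero control gives $e^{-itH_0}$. The constant control $-\xi/t$ on $[0,t]$ gives $e^{-i(tH_0-\xi\cdot x)}$, which converges strongly to $K_\xi$ as $t\to0$. $\square$

### 2.4 Propagation Estimates

Let $a=s\omega$ with $s>0$ and $|\omega|=1$. We define
$$
O_a:=\{x:[x,x+a]\subset\Omega\},\qquad \Theta_a:=\tau_a1_{O_a}.
$$
The operator $\Theta_a$ translates by $a$ and discards whatever meets the wall. We compare it with the high-velocity evolution
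$$
W_{a,N}:=e^{isN/2}\,K_{-N\omega}\,e^{-isH_0/(2N)}\,K_{N\omega}.
$$
Let $\varphi\in C_0^\infty(\Omega)$ be a unit vector, and set $\psi(t):=e^{-itH_0}K_{N\omega}\varphi$. By the conservation laws, as $N\to\infty$ and uniformly in $t$,
$$
\|\nabla\psi(t)\|^2=N^2+O(N),\qquad \|(H_0-N^2)\psi(t)\|=O(N). \tag{2.2}
$$

**LEMMA 2.2.** *Let $W_a$ be any weak limit of $W_{a,N}$ along a sequence $N\to\infty$.*

1. *$W_a=\Theta_a$ on $L^2(O_a)$, and $W_a^*=\Theta_a^*$ on $L^2(O_a+a)$.*
2. *For every $\varphi\in L^2(\Omega)$, $W_a\varphi$ vanishes at distance greater than $s$ from the support of $\varphi$.*
3. *$\mathcal S_0$ contains $W_a$ and all scalars of modulus one.*

*Proof:* Let $\varphi\in C_0^\infty(O_a)$. For $0\le t\le s/(2N)$ the function $e^{iN\omega\cdot x-iN^2t}\varphi(x-2Nt\omega)$ has compact support in $\Omega$. It solves the free Schrödinger equation up to an error of norm $\|\Delta\varphi\|$. By Duhamel's formula and unitarity,
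$$
\|W_{a,N}\varphi-\tau_a\varphi\|=\|\varphi-W_{a,N}^*\tau_a\varphi\|\le \frac{s}{2N}\|\Delta\varphi\|.
$$
This proves 1.

Now let $\varphi$ and $\psi$ be as in (2.2). Let $g=e^{\lambda h}$, where $\lambda>0$ and $h\in C^\infty(\mathbb R^n)$ is real with $|\nabla h|\le1$. By (2.2),
$$
\|g\nabla\psi\|^2=\operatorname{Re}\langle g^2\psi,H_0\psi\rangle-\operatorname{Re}\int\overline\psi\,\nabla(g^2)\cdot\nabla\psi=N^2\|g\psi\|^2+O(N).
$$
Therefore
$$
\frac{d}{dt}\|g\psi\|^2=2\operatorname{Im}\int\overline\psi\,\nabla(g^2)\cdot\nabla\psi\le4\lambda\|g\psi\|\,\|g\nabla\psi\|\le4\lambda N\|g\psi\|^2+O(N^{1/2}).
$$
We apply Gronwall's inequality up to time $s/(2N)$ and pass to the weak limit. This gives $\|gW_a\varphi\|\le e^{\lambda s}\|g\varphi\|$. By approximation, the inequality holds for all $\varphi\in L^2(\Omega)$ and all $1$-Lipschitz $h$. Taking $h$ to be the distance to the support of $\varphi$ and letting $\lambda\to\infty$ proves 2.

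By Lemma 2.1, $e^{-isN/2}W_{a,N}\in\mathcal S_{s/(2N)}$. Given $|c|=1$, let $N\to\infty$ through values with $e^{-isN/2}=c$. We find that $cW_a\in\mathcal S_0$ for some weak limit $W_a$. By 1, any such limits converge strongly to $I$ as $s\to0$, so $cI\in\mathcal S_0$. It follows that $W_{a,N}\in\mathcal S_{s/(2N)}$ for all $N$, which proves 3. $\square$

A change of origin multiplies each propagator by a scalar. By statement 3 it does not change the sets $\mathcal S_T$. We may therefore assume that $0\in\Omega$.

Under (S), we call a real function $f\in C^\infty(\overline\Omega)$ *admissible* if $\partial_\nu f\ge0$ on $\partial\Omega$.

**LEMMA 2.3.** *Assume (S), and let $\varphi\in C_0^\infty(\Omega)$ be a unit vector. There is a constant $C_{a,\varphi}$ such that, for all admissible $f$ and $N\ge1$,*
$$
\int f\,|W_{a,N}\varphi|^2\le\int(f+a\cdot\nabla f)|\varphi|^2+\frac{|a|^2}{2}\|D^2f\|_\infty+\frac{C_{a,\varphi}}{N}\|f\|_{C^4}.
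$$

*Proof:* The solution $\psi(t)$ belongs to the domain of every power of $H_0$, so it is smooth up to the boundary. For $M(t):=\int f|\psi(t)|^2$, the virial identities are $M'=2\operatorname{Im}\int\overline\psi\,\nabla f\cdot\nabla\psi$ and
$$
M''=4\int\sum_{j,k}\partial_j\partial_kf\,\partial_j\psi\,\partial_k\overline\psi-\int\Delta^2f\,|\psi|^2-2\int_{\partial\Omega}\partial_\nu f\,|\partial_\nu\psi|^2 .
$$
The boundary term is nonpositive. By (2.2),
$$
M''\le4N^2\|D^2f\|_\infty+O(N)\|f\|_{C^4}.
$$
Also, $M'(0)=2N\int\omega\cdot\nabla f\,|\varphi|^2+O(1)\|f\|_{C^1}$. Taylor's formula at $t=s/(2N)$ gives the result. $\square$

### 2.5 Reflected Paths

In this subsection we assume (S). Let $v:[0,S]\to\mathbb R^n$ be measurable with $|v|\le1$. A *reflected path* is a Lipschitz function $X:[0,S]\to\overline\Omega$ such that, almost everywhere,
$$
X'=v-\lambda\,\nu(X),\qquad \lambda\ge0,\qquad \lambda=0\ \text{ when }X\in\Omega. \tag{2.3}
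$$
Such a path exists for every initial point [17]. Indeed, let $\pi$ be the nearest-point projection onto $\overline\Omega$. For large $k$, the solution of $X'=v-k(X-\pi X)$ satisfies $k|X-\pi X|\le1$, and a subsequence converges to a solution of (2.3).

We have $X'\cdot\nu(X)=0$ at almost every time when $X\in\partial\Omega$. Hence
$$
|X'|^2=|v|^2-\lambda^2\quad\text{almost everywhere}. \tag{2.4}
$$

By the exterior ball condition, there is $\kappa>0$ such that $(x-y)\cdot\nu(x)\ge-\kappa|x-y|^2$ for $x\in\partial\Omega$ and $y\in\overline\Omega$. Choose a smooth function $b$ with $\nabla b=\nu$ on $\partial\Omega$, and define
$$
w(x,y):=|x-y|^2e^{2\kappa(b(x)+b(y))}.
$$
Then, for some constant $C_0$,
$$
\nu(x)\cdot\nabla_xw\ge0\ \ (x\in\partial\Omega),\qquad \nu(y)\cdot\nabla_yw\ge0\ \ (y\in\partial\Omega),\qquad |(\nabla_x+\nabla_y)w|\le C_0w. \tag{2.5}
$$
Two reflected paths with the same $v$ therefore satisfy $\frac d{dt}w(X,Y)\le C_0w(X,Y)$. It follows that (2.3) has a unique solution and that the map $\Phi_v:X(0)\mapsto X(S)$ is Lipschitz.

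Let $\mathcal F$ be the semigroup of all the maps $\Phi_v$. Every $1$-Lipschitz path in $\overline\Omega$ solves (2.3) with $v=X'$ and $\lambda=0$. So $\mathcal F$ acts transitively on $\overline\Omega$.

**LEMMA 2.4.** *There are a point $z_0$ and a relatively open neighborhood $\mathcal V$ of $z_0$ in $\overline\Omega$ with the following properties.*

1. *Some sequence in $\mathcal F$ converges to the constant map $z_0$, uniformly on $\mathcal V$.*
2. *For all $x,y\in\overline\Omega$ there is $\Phi\in\mathcal F$ with $\Phi(x),\Phi(y)\in\mathcal V$.*

*Proof:* Let $z_0$ maximize $|x|$ on $\overline\Omega$, and set $R=|z_0|$ and $e=z_0/R$. The principal curvatures at $z_0$ are at least $1/R$. Hence $(x-z_0)\cdot\nu(x)\ge0$ on the part of $\partial\Omega$ inside a small open ball centered at $z_0$. Let $\mathcal V$ be the intersection of this ball with $\overline\Omega$.

The inequality $|x|\le R$ gives $2e\cdot(x-z_0)\le-|x-z_0|^2/R$. Thus, for $v=e$ and $X\in\mathcal V$,
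$$
\frac d{dt}|X-z_0|^2\le-\frac1R|X-z_0|^2 .
$$
This proves 1.

Let $\Gamma$ be the closure of $\{(\Phi(x),\Phi(y)):\Phi\in\mathcal F\}$. It is compact and invariant under $\mathcal F$. Let $\ell(x',y')$ be the length of a shortest path in $\overline\Omega$ from $x'$ to $y'$. This function is finite and lower semicontinuous, so it has a minimum $\ell_*$ on $\Gamma$, attained at some $(x',y')$.

Suppose that $\ell_*>0$. Let $v$ be the velocity of a shortest path from $x'$ to $y'$, parametrized by arc length. Then $\Phi_v(x')=y'$, so $(y',\Phi_v(y'))\in\Gamma$. By (2.4), the reflected path starting at $y'$ has length $\int_0^{\ell_*}\sqrt{1-\lambda^2}\,dt$. Minimality forces $\lambda=0$. Hence $\Phi_v(y')=y'+(y'-x')$, and $(y',\Phi_v(y'))$ is again a minimizer. By iteration, $x'+k(y'-x')\in\overline\Omega$ for all $k\geq0$. This is impossible, since $\Omega$ is bounded.

Thus $\Gamma$ meets the diagonal. By transitivity $(z_0,z_0)\in\Gamma$, and 2 follows. $\square$

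### 2.6 The Zeno Product Formula

We need the following result [15, Theorem 2.1 and its corollaries].

**THEOREM 2.5 (Exner–Ichinose).** *Let $H\ge0$ be self-adjoint on a separable Hilbert space, and let $P$ be an orthogonal projection. Suppose that the form $f\mapsto\|H^{1/2}Pf\|^2$ is densely defined, and let $H_P$ be the associated operator. Then there is a sequence of integers $k\to\infty$ such that, for almost every $t$,*
$$
\big(Pe^{-itH/k}P\big)^k\to e^{-itH_P}P\quad\text{strongly}.
$$

We apply it with $H=H_0$, or $H=-\Delta$ on $\mathbb R^n$, and with $P=1_D$, where $D$ is an open convex subset of the underlying domain. The form is then densely defined. By Subsection 2.1, the limit is $e^{-itH_D}1_D$.

## 3 Control at High Velocity

### 3.1 Translations and Projections

The part of a fast packet that hits the wall acquires a large momentum, so we expect it to vanish in the weak limit. The next lemma makes this precise.

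**LEMMA 3.1.** *$\Theta_a\in\mathcal S_0$ for every $a\neq0$.*

*Proof:* Fix the direction $\omega$. Call $z\in\partial\Omega$ an *exit point* if $z-\sigma\omega\in\Omega$ for all small $\sigma>0$, and an *entry point* if $z+\sigma\omega\in\Omega$ for all small $\sigma>0$. We claim that there is a closed null set $Z$, invariant under translations along $\omega$, with the following property. For each $\delta>0$, the set $F_\delta$ of exit points at distance at least $\delta$ from $Z$ is at positive distance from the set of entry points.

Under (S), take $Z=\{z\in\partial\Omega:\nu(z)\cdot\omega=0\}+\mathbb R\omega$. It is null by Sard's theorem, applied to the projection of $\partial\Omega$ onto $\omega^\perp$. Exit points satisfy $\nu\cdot\omega\ge0$ and entry points satisfy $\nu\cdot\omega\le0$. The claim follows by compactness.

Under (C), let $Z$ be the boundary of the convex cylinder $\Omega+\mathbb R\omega$. Suppose that points $z_k\in F_\delta$ and entry points $z_k'$ have a common limit $z$. Then $z$ lies in the open cylinder, so $z+\sigma\omega\in\Omega$ for some $\sigma\ne0$. If $\sigma>0$, convexity gives $z_k\in\Omega$ for large $k$. If $\sigma<0$, it gives $z_k'\in\Omega$. Both are impossible, and the claim is proved.

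Let $\psi$ vanish in the $\delta$-neighborhood of $Z$. Let $a'=s\omega$ and $\psi_2:=1_{\Omega\setminus O_{a'}}\psi$. The support of $\psi_2$ lies within distance $s$ of $F_\delta$. By statement 2 of Lemma 2.2, the support of $W_{a'}\psi_2$ lies within distance $2s$ of $F_\delta$. By statement 1, $W_{a'}\psi_2$ vanishes on $O_{a'}+a'$, so its support also lies within distance $s$ of the entry points. Hence $W_{a'}\psi_2=0$ for $s<s_0(\delta)$, and then $W_{a'}\psi=\Theta_{a'}\psi$.

The function $\Theta_{a'}\psi$ again vanishes in the $\delta$-neighborhood of $Z$. Therefore, for large $k$,
$$
W_{a/k}^k\psi=\Theta_{a/k}^k\psi=\Theta_a\psi .
$$
Such $\psi$, with $\delta>0$ arbitrary, are dense. So $\Theta_a$ is a strong limit of elements of $\mathcal S_0$. $\square$

**LEMMA 3.2.** *There is an open convex set $B$, with $0\in B\subset\Omega$, such that $P_r:=1_{rB}\in\mathcal S_0$ for $0<r\le1$. Under (S) we can take a ball centered at $0$, and under (C) we can take $B=\Omega$. Moreover,*
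$$
e^{-itH_{rB}}P_r\in\mathcal S_t,\qquad t\ge0. \tag{3.1}
$$

*Proof:* Let $\gamma$ be a closed polygonal path based at $0$. The product of the operators $\Theta_a$ along its edges is the indicator of $\Omega_\gamma:=\{x:x+\gamma\subset\Omega\}$. It is enough to find a sequence of paths for which $rB\subset\bigcap\Omega_\gamma\subset r\overline B$. The finite products of the indicators then converge strongly to $P_r$.

Under (S), choose $r_0>0$ so that, for every $z\in\partial\Omega$, the open ball of radius $r_0$ centered at $z-r_0\nu(z)$ lies in $\Omega$. These centers form a compact subset of the connected set $\Omega$. So there is $0<\rho<r_0$ such that each center is joined to $0$ by a polygonal path at distance greater than $\rho$ from $\partial\Omega$. Let $B$ have radius $\rho$.

Given a unit vector $\omega$, let $z$ maximize $\omega\cdot x$ on $\overline\Omega$, so that $\nu(z)=\omega$. Let $\gamma$ go from $0$ to $z-r_0\omega$ along such a path, continue straight to $z-r\rho\,\omega$, and return the same way. Then
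$$
rB\subset\Omega_\gamma\subset\{\omega\cdot x<r\rho\}.
$$
A dense sequence of directions gives the required paths.

Under (C), let $\gamma$ go straight from $0$ to $(1-r)y$ and back, where $y\in\Omega$. By convexity, $r\Omega\subset\Omega_\gamma$. Let $h$ be the support function of $\Omega$. If $x\in\Omega_\gamma$ for a dense sequence of points $y$, then $\omega\cdot x+(1-r)h(\omega)\le h(\omega)$ for all $\omega$. Hence $x\in r\overline\Omega$.

Finally, $(P_re^{-itH_0/k}P_r)^k\in\mathcal S_t$. Theorem 2.5 gives (3.1) for almost every $t>0$. Continuity from the left gives it for all $t>0$. $\square$

### 3.2 Gathering the Wave Function

Under (S) we must move the wave function into $B$ with almost no loss of norm. We use many short displacements, each one so fast that the momenta created by the previous ones are negligible. The probability density then follows the reflected paths.

**LEMMA 3.3.** *Let $\psi_1,\dots,\psi_m\in L^2(\Omega)$ be orthonormal, and let $T,\eta>0$. There are $U\in\mathcal U_T$ and orthonormal $\chi_1,\dots,\chi_m\in L^2(B)$ such that $\|U\psi_j-\chi_j\|<\eta$ for all $j$.*

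*Proof:* Under (C) take $U=I$. Assume (S), and set
$$
\mu_U:=\frac1m\sum_j|U\psi_j|^2\,dx .
$$
Let $\mathcal K$ be the set of weak limits of sequences $\mu_{U_k}$ with $U_k\in\mathcal U_{T_k}$ and $T_k\to0$. It is a nonempty compact set of probability measures on $\overline\Omega$. It suffices to prove that the Dirac mass $\delta_0$ belongs to $\mathcal K$. Indeed, in that case $\|(I-P_1)U_k\psi_j\|\to0$ along some such sequence, and we can orthonormalize the vectors $P_1U_k\psi_j$.

*Step 1.* For $\mu\in\mathcal K$ and $a\in\mathbb R^n$, there is $\mu'\in\mathcal K$ such that
$$
\int f\,d\mu'\le\int(f+a\cdot\nabla f)\,d\mu+\frac{|a|^2}2\|D^2f\|_\infty\quad\text{for all admissible }f. \tag{3.2}
$$
We may assume that $a\ne0$. Let $\mu_{U_k}\to\mu$. Approximate each $U_k\psi_j$ within $1/k$ by a unit vector $\varphi_{jk}\in C_0^\infty(\Omega)$. Choose $N_k\ge k$ with $C_{a,\varphi_{jk}}/N_k\le1/k$ for all $j$.

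The operator $W_{a,N_k}$ is unitary and belongs to $\mathcal S_{|a|/(2N_k)}$. Weak convergence of unitaries to a unitary is strong. So there is a propagator $U_k'$, of duration $O(1/k)$, that approximates $W_{a,N_k}$ within $1/k$ on the vectors $U_k\psi_j$. By Lemma 2.3, any limit point of $\mu_{U_k'U_k}$ satisfies (3.2).

*Step 2.* If $\mu\in\mathcal K$ and $\Phi=\Phi_v\in\mathcal F$, then the push-forward $\Phi_*\mu$ belongs to $\mathcal K$.

Put $t_l=lS/k$ and $a_l=\int_{t_l}^{t_{l+1}}v\,dt$. Starting from $\mu$, apply Step 1 successively with $a_0,\dots,a_{k-1}$. Let $\mu'\in\mathcal K$ be a limit point of the final measures as $k\to\infty$.

Let $f(t,x)$ be admissible for each $t$. Suppose that $f$ and $\nabla f$ are Lipschitz in $t$ uniformly in $x$, that $D^2f$ is bounded, and that $\partial_tf+v\cdot\nabla f\le0$. Then
$$
f(t_{l+1},x)+a_l\cdot\nabla f(t_{l+1},x)\le f(t_l,x)+O(k^{-2}).
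$$
Summing (3.2) over $l$ and letting $k\to\infty$, we obtain
$$
\int f(S,x)\,d\mu'\le\int f(0,x)\,d\mu. \tag{3.3}
$$

Let $\theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\delta>0$ and the reflected path $Y$ starting at $y$, define
$$
f_y(t,x):=\theta\big(\delta^{-1}e^{-C_0t}w(x,Y(t))\big).
$$
By (2.3) and (2.5), $f_y$ satisfies the conditions for (3.3). So does any finite product of these nonnegative functions.

Given a compact set $E\subset\overline\Omega$, cover it by finitely many sets $\{w(\cdot,y_i)<\delta\}$ with $y_i\in E$. Take $f=\prod_if_{y_i}$. Then $f(0,\cdot)$ vanishes on $E$, and $f(S,\cdot)=1$ outside an $O(\sqrt\delta)$-neighborhood of $\Phi(E)$. Letting $\delta\to0$ in (3.3) gives $\mu'(\Phi(E))\ge\mu(E)$.

It follows that $\mu'(F)\ge\Phi_*\mu(F)$ for every closed set $F$. Both measures are regular probability measures, so they are equal.

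*Step 3.* The function $(\mu,x)\mapsto\mu(\{x\})$ is upper semicontinuous on $\mathcal K\times\overline\Omega$. Let its maximum $\alpha\geq0$ be attained at $(\mu,x)$.

Suppose that $\alpha<1$. Choose $y\ne x$ in the support of $\mu$, and take $\Phi$ as in statement 2 of Lemma 2.4. The relatively open set $\Phi^{-1}(\mathcal V)$ contains both $x$ and $y$, so $\Phi_*\mu(\mathcal V)>\alpha$. Now push $\Phi_*\mu$ forward by the sequence in statement 1 of Lemma 2.4, and take a limit point. By Step 2 we obtain a measure in $\mathcal K$ with an atom of mass greater than $\alpha$. This is a contradiction.

Thus $\delta_x\in\mathcal K$ for some $x$. By Step 2 and transitivity, $\delta_0\in\mathcal K$. $\square$

### 3.3 Compression

We now shrink the effective wall at constant speed. The important point is that the rescaled state remains in a compact set, however small the final scale is.

**LEMMA 3.4.** *Let $T>0$. For $0<\varepsilon<1$ there are unitary operators $G_\varepsilon$ on $L^2(B)$ such that $\Lambda_\varepsilon G_\varepsilon P_1\in\mathcal S_T$. For each $\chi\in L^2(B)$, the set $\{G_\varepsilon\chi:0<\varepsilon<1\}$ is relatively compact.*

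*Proof:* Put $L(t)=1-t/T$, $\sigma(t)=\int_0^tL^{-2}$ and $t_\varepsilon=T(1-\varepsilon)$. We take
$$
G_\varepsilon:=e^{-i\varepsilon|x|^2/(4T)}\,e^{-i\sigma(t_\varepsilon)H_B}\,e^{i|x|^2/(4T)} .
$$
The orbits of $e^{-i\sigma H_B}$ are relatively compact, because $H_B$ has an orthonormal basis of eigenfunctions. This proves the second assertion.

Let $H_Bg=\lambda g$, and define, for $0\le t\le t_\varepsilon$,
$$
\phi(t,x):=L^{-n/2}\exp\Big(-\frac{i|x|^2}{4TL}-i\lambda\sigma(t)\Big)\,g(x/L).
$$
The extension of $g$ by zero belongs to $H^1(\mathbb R^n)$ and has compact support. Hence $\phi$ is continuously differentiable in $t$ with values in $L^2(\Omega)$. Moreover, $\phi(t)$ is in the domain of $H_{L(t)B}$, and direct differentiation gives $i\partial_t\phi=H_{L(t)B}\,\phi$.

The vectors $\Lambda_L^*H_{LB}\,\phi(t)$ form a compact set, and $H_{LB}=L^{-2}\Lambda_LH_B\Lambda_L^*$. Consequently, uniformly in $t$ as $h\downarrow0$,
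$$
e^{-ihH_{L(t)B}}P_{L(t)}\phi(t)=\phi(t)-ihH_{L(t)B}\phi(t)+o(h)=\phi(t+h)+o(h).
$$
Take $h=t_\varepsilon/k$. Let $A_k$ be the time-ordered product of the contractions $e^{-ihH_{L(t)B}}P_{L(t)}$ for $t=0,h,\dots,(k-1)h$. By (3.1), $A_k\in\mathcal S_T$. Adding the errors, we obtain
$$
A_k\phi(0)\to\phi(t_\varepsilon)=\Lambda_\varepsilon G_\varepsilon\phi(0).
$$
The vectors $\phi(0)$ span a dense subspace of $L^2(B)$, and $A_k=A_kP_1$. Hence $A_k\to\Lambda_\varepsilon G_\varepsilon P_1$ strongly. $\square$

### 3.4 Reflection at a Flat Wall

Let $\mathcal M$ be the set of contractions $A$ on $L^2(\mathbb R^n)$ with the following property: for every $T>0$ there are $A_\varepsilon\in\mathcal S_T$ such that
$$
\Lambda_\varepsilon^*A_\varepsilon\Lambda_\varepsilon\to A\quad\text{strongly as }\varepsilon\to0 .
$$
On contractions the strong topology is metrizable and multiplication is jointly continuous. Hence $\mathcal M$ is a strongly closed semigroup.

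We denote by $\mathcal N$ the set of outer unit normals at the regular boundary points of $B$.

**LEMMA 3.5.** *$\mathcal M$ contains the scalars of modulus one, the operators $K_\xi$ and $\tau_a$, and $e^{it\Delta}$ for $t\ge0$. If $\omega\in\mathcal N$ and $\Pi=\{\omega\cdot x<0\}$, it also contains $e^{-itH_\Pi}1_\Pi$ for $t\ge0$.*

*Proof:* For the first assertion, take as $A_\varepsilon$ a scalar, $K_{\xi/\varepsilon}$, $\Theta_{\varepsilon a}$ and $e^{-i\varepsilon^2tH_0}$, respectively. In the last case we use the criterion of Subsection 2.2 with the core $C_0^\infty(\mathbb R^n)$, and the fact that $\varepsilon^{-1}\Omega$ exhausts $\mathbb R^n$.

Let $\omega$ be the normal at the regular point $z\in\partial B$. For a fixed small $r$,
$$
1_{r(B-z)}=\Theta_{-rz}P_r\Theta_{rz}\in\mathcal S_0 .
$$
As $\varepsilon\downarrow0$, the sets $\varepsilon^{-1}r(B-z)$ increase to $\Pi$. Thus $1_\Pi\in\mathcal M$. Theorem 2.5 and continuity in $t$ complete the proof. $\square$

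Let $\mathcal P$ be the set of real measurable functions $f$ on $\mathbb R^n$ such that $e^{itf}\in\mathcal M$ for all $t\in\mathbb R$. It is a vector space, it contains the affine functions, and it is closed under convergence almost everywhere.

**LEMMA 3.6.** *If $\omega\in\mathcal N$, every real continuous function of $\omega\cdot x$ belongs to $\mathcal P$.*

*Proof:* Choose coordinates with $x_1=-\omega\cdot x$, so that $\Pi=\{x_1>0\}$. In this proof $K_\lambda$ and $\tau_c$ act in the variable $x_1$. Let $R$ be the reflection $x_1\mapsto-x_1$, and put $E_t=e^{-itH_\Pi}1_\Pi$.

Fix $0\le c\le\ell$ and $\xi\in\mathbb R$. Set $t_1=c/(2N)$ and $t_2=(\ell-c)/(2N)$, and consider
$$
M_{N,\xi}:=-e^{iN\ell/2}\,K_{-N}\,E_{t_2}\,K_\xi\,E_{t_1}\,K_{-N}\in\mathcal M .
$$
Let $\psi$ be supported in the slab $\{0\le x_1\le\ell\}$. Under odd extension, $E_t$ becomes $e^{it\Delta}$ and $K_\xi$ becomes $e^{i\xi|x_1|}$. Both commute with $R$, so
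$$
E_{t_2}K_\xi E_{t_1}K_{-N}\psi=1_\Pi(I-R)\,e^{it_2\Delta}e^{i\xi|x_1|}e^{it_1\Delta}K_{-N}\psi .
$$
The Galilean identity $e^{it\Delta}K_{-N}=e^{-itN^2}K_{-N}\tau_{-2Nt}e^{it\Delta}$ gives, as $N\to\infty$,
$$
e^{it_2\Delta}e^{i\xi|x_1|}e^{it_1\Delta}K_{-N}\psi=e^{-iN\ell/2}K_{-N}\tau_{-\ell}\big(e^{i\xi|x_1-c|}\psi\big)+o(1).
$$
The main term is supported in $\{x_1\le0\}$, where $1_\Pi(I-R)$ acts as $-R$. Since $RK_{-N}=K_NR$, we conclude that
$$
M_{N,\xi}\psi\to R\tau_{-\ell}\big(e^{i\xi|x_1-c|}\psi\big).
$$
The operator $R\tau_{-\ell}$ is the reflection $x_1\mapsto\ell-x_1$, which preserves the slab. Therefore
$$
M_{N,0}M_{N,\xi}\psi\to e^{i\xi|x_1-c|}\psi .
$$

Conjugation by translations allows an arbitrary slab, and functions of compact support are dense. As $\mathcal M$ is strongly closed, $|x_1-c|\in\mathcal P$ for every $c\in\mathbb R$. These functions and the affine ones span the continuous piecewise affine functions of $x_1$ with finitely many break points. Pointwise limits give all continuous functions of $x_1$. $\square$

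**LEMMA 3.7.** *Every real measurable function belongs to $\mathcal P$.*

*Proof:* Define
$$
\Sigma:=\{k\in\mathbb R^n:\cos(k\cdot x+\theta)\in\mathcal P\text{ for all }\theta\}.
$$
This set is closed. By Lemma 3.6 it contains $\mathbb R\omega$ for every $\omega\in\mathcal N$. We first show that
$$
\mathbb Rk\subset\Sigma,\quad \mathbb Rk'\subset\Sigma,\quad k\cdot k'\ne0\quad\Longrightarrow\quad k+k'\in\Sigma. \tag{3.4}
$$
Let $f=\alpha\cos(k\cdot x+\theta)+\beta\cos(k'\cdot x+\theta')$, which belongs to $\mathcal P$. The criterion of Subsection 2.2 gives the strong limit
$$
e^{-if/\sqrt t}\,e^{it\Delta}\,e^{if/\sqrt t}=\exp\Big(-i\big(-i\sqrt t\,\nabla+\nabla f\big)^2\Big)\to e^{-i|\nabla f|^2}\qquad(t\downarrow0).
$$
Hence $e^{-i|\nabla f|^2}\in\mathcal M$. The two square terms in $|\nabla f|^2$ belong to $\mathcal P$, because $2k,2k'\in\Sigma$, and so they can be removed. The remaining term is
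$$
2\alpha\beta\,(k\cdot k')\sin(k\cdot x+\theta)\sin(k'\cdot x+\theta').
$$
Since $\alpha\beta$ is an arbitrary real number, this product of sines belongs to $\mathcal P$ for all $\theta,\theta'$. The addition formula now gives (3.4).

Let $E\subset\Sigma$ be a linear subspace of maximal dimension. It is nonzero. If $\omega\in\mathcal N$ is not orthogonal to $E$, then (3.4) and the closedness of $\Sigma$ give $E+\mathbb R\omega\subset\Sigma$, so $\omega\in E$. Thus $\mathcal N\subset E\cup E^\perp$.

If $E\ne\mathbb R^n$, it follows from Subsection 2.1 that $B$ is a product. But $B$ is either a ball or a container satisfying (C). Hence $\Sigma=\mathbb R^n$.

So $\mathcal P$ contains all real trigonometric polynomials. By approximation it contains all real continuous functions, and then all real measurable ones. $\square$

**LEMMA 3.8.** *Let $(g_j)_{j\le m}$ and $(e_j)_{j\le m}$ be orthonormal families in $L^2(\mathbb R^n)$, and let $\eta>0$. There is $A\in\mathcal M$ with $\|Ag_j-e_j\|<\eta$ for all $j$.*

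*Proof:* Let $F$ be the unitary Fourier transform. The identity
$$
e^{i\Delta/2}=e^{-i\pi n/4}\,e^{i|x|^2/2}\,F\,e^{i|x|^2/2}
$$
and Lemma 3.7 show that $F\in\mathcal M$. Hence $F^{-1}=F^3\in\mathcal M$.

Let $\mathfrak g$ be the set of bounded self-adjoint operators $X$ such that $e^{itX}\in\mathcal M$ for all real $t$. By Lie's product and commutator formulas, $\mathfrak g$ is a real vector space that is closed under $i[\cdot,\cdot]$. It contains all indicators. It also contains $\tau_a+\tau_{-a}=F^{-1}\,2\cos(a\cdot x)\,F$.

Consider a grid of equal cubes. If $Q$ and $Q'=Q+a$ are two distinct cubes of the grid, then
$$
i\big[1_{Q'},\,i[1_Q,\tau_a+\tau_{-a}]\big]=\tau_a1_Q+1_Q\tau_{-a}\in\mathfrak g .
$$
Take any finite collection of cubes, and identify $L^2$ of their union with $\mathbb C^p\otimes L^2(Q)$ by translations. The operators just obtained and the indicators of the cubes generate all the operators $Y\otimes I$ with $Y$ Hermitian. Hence every unitary transformation of the span of the indicators of these cubes is the restriction of an element of $\mathcal M$.

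Finally, both families can be approximated by orthonormal families in one such span. $\square$

### 3.5 Density of the Propagators

We can now prove the main result.

**THEOREM 3.9 (Small-Time Control of the Propagator).** *Let $\Omega\subset\mathbb R^n$, $n\ge2$, be bounded, open and connected. Suppose that $\Omega$ has $C^\infty$ boundary, or that it is convex and not a product. Let $V\in L^\infty(\Omega)$ be real and let $T>0$. For every unitary $U_*$ on $L^2(\Omega)$, all $\psi_1,\dots,\psi_m\in L^2(\Omega)$ and every $\eta>0$, there is $u\in C_0^\infty((0,T);\mathbb R^n)$ such that*
$$
\|U^V_u(T)\psi_j-U_*\psi_j\|<\eta,\qquad j=1,\dots,m .
$$

*Proof:* We first prove that every unitary $U_*$ belongs to $\mathcal S_0$. Fix $t,\delta>0$, an orthonormal family $(\psi_j)_{j\le m}$ in $L^2(\Omega)$, and a real-valued orthonormal family $(e_j)_{j\le m}$ in $L^2(\mathbb R^n)$. We claim that, for every sufficiently small $\varepsilon$, there is $A\in\mathcal S_{3t}$ with
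$$
\|A\psi_j-\Lambda_\varepsilon e_j\|<3\delta,\qquad j=1,\dots,m. \tag{3.5}
$$

Lemma 3.3 gives $U\in\mathcal U_t$ and orthonormal $\chi_j\in L^2(B)$ with $\|U\psi_j-\chi_j\|<\delta$. Lemma 3.4 gives an element of $\mathcal S_t$ that maps each $\chi_j$ to $\Lambda_\varepsilon G_\varepsilon\chi_j$.

The orthonormal families $(G_\varepsilon\chi_j)_j$, $0<\varepsilon<1$, form a relatively compact set. So there are finitely many orthonormal families $(g^l_j)_j$ such that, for each $\varepsilon$, some $l$ satisfies $\|G_\varepsilon\chi_j-g^l_j\|<\delta$ for all $j$. By Lemma 3.8 and the definition of $\mathcal M$, for all small $\varepsilon$ and all $l$ there is $A_{l,\varepsilon}\in\mathcal S_t$ with
$$
\|A_{l,\varepsilon}\Lambda_\varepsilon g_j^l-\Lambda_\varepsilon e_j\|<\delta .
$$
Composing the three contractions proves (3.5).

Put $\varphi_j=U_*\psi_j$, and apply the claim also to the family $(\overline{\varphi_j})$. For a common small $\varepsilon$ we obtain $A'\in\mathcal S_{3t}$ with $\|A'\overline{\varphi_j}-\Lambda_\varepsilon e_j\|<3\delta$. By Lemma 2.1, $A'':=(A')^{\rm t}A\in\mathcal S_{6t}$. Since $\Lambda_\varepsilon e_j$ is a real unit vector,
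$$
\big|\langle\varphi_j,A''\psi_j\rangle-1\big|=\big|\langle\overline{A'\overline{\varphi_j}},A\psi_j\rangle-1\big|\le6\delta .
$$
As $A''$ is a contraction, $\|A''\psi_j-U_*\psi_j\|^2\le12\delta$. Let the $\psi_j$ run through an orthonormal basis and let $\delta\to0$. We find that $U_*\in\mathcal S_{6t}$ for every $t>0$, that is, $U_*\in\mathcal S_0$.

We now restore the potential. Set $H=H_0+V$, and apply what we have proved to the unitary $U_*e^{iTH}$. There are piecewise constant controls $u_k$, of durations $T_k\to0$, such that $U^0_{u_k}(T_k)\to U_*e^{iTH}$ weakly. The limit is unitary, so the convergence is strong. By (2.1),
$$
U^V_{u_k}(T_k)\,e^{-i(T-T_k)H}\to U_*\quad\text{strongly}.
$$
The left-hand side is the propagator at time $T$ of the control that vanishes until time $T-T_k$ and then follows $u_k$. By (2.1) again, we can replace this control by a function in $C_0^\infty((0,T);\mathbb R^n)$ that is close to it in $L^1$. $\square$

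### 3.6 States, Density Matrices and Convex Containers

Theorem 3.9 has the following consequences.

**THEOREM 3.10.** *Under the hypotheses of Theorem 3.9, any unit vector of $L^2(\Omega)$ can be steered arbitrarily close to any other unit vector in time $T$. Any density matrix can be steered in time $T$ arbitrarily close, in trace norm, to any unitarily equivalent density matrix.*

*Proof:* The unitary group acts transitively on unit vectors. If $U_k\to U_*$ strongly and $\varrho$ is of trace class, then $U_k\varrho U_k^*\to U_*\varrho U_*^*$ in trace norm. $\square$

**THEOREM 3.11.** *Let $\Omega\subset\mathbb R^n$, $n\geq 2$, be bounded, open and convex, and let $V\in L^\infty(\Omega)$ be real. The following statements are equivalent.*

1. *$\Omega$ is not a product.*
2. *For every $T>0$, the propagators $U^V_u(T)$ are strongly dense in the unitary group.*
3. *For every $T>0$, any unit vector can be steered arbitrarily close to any other unit vector in time $T$.*

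*Proof:* Theorem 3.9 shows that 1 implies 2, and clearly 2 implies 3.

Suppose that $\Omega=\Omega_1\times\Omega_2$. Then every $U^0_u(T)$ is a tensor product of unitaries on $L^2(\Omega_1)$ and $L^2(\Omega_2)$. Choose orthonormal $f_1,f_2\in L^2(\Omega_1)$ and orthonormal $g_1,g_2\in L^2(\Omega_2)$. The unit vector
$$
\varphi=2^{-1/2}(f_1\otimes g_1+f_2\otimes g_2)
$$
is at distance at least $2^{-1/2}$ from every product vector. By (2.1), every control satisfies
$$
\|U^V_u(T)(f_1\otimes g_1)-\varphi\|\ge2^{-1/2}-T\|V\|_\infty .
$$
Hence 3 fails for small $T$. $\square$
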